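# Stochastic mean curvature flow with Hölder noise, and a global sharp interface limit for the stochastic Allen–Cahn equation above the exponent 1/2

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a global-in-time sharp interface limit, in every dimension $d\ge2$, for a stochastic Allen–Cahn equation whose noise is white in time and only $\alpha$-Hölder in space, with $\alpha>\frac12$. The noise is not mollified, and the convergence holds at an algebraic rate through all singularities. The limit extends stochastic mean curvature flow continuously from smooth to non-differentiable noises. For $\alpha<\frac12$ no continuous extension exists. The main tool is a monotonicity theorem: one can halve the interface width and refine the noise while keeping solutions ordered, at the price of a drift which is summable over dyadic scales.

## 1 Introduction and main result

Let $d\ge2$, and let $\mathcal V_0$ be an open subset of the unit torus $\mathbb T^d$ with smooth boundary. This article concerns the limit $\varepsilon\to0$ of
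$$
du_\varepsilon=\big(\Delta u_\varepsilon+2\varepsilon^{-2}u_\varepsilon(1-u_\varepsilon^2)\big)dt+\varepsilon^{-1}(1-u_\varepsilon^2)\sum_j\sigma_j(x)\circ dB^j,\qquad u_\varepsilon(0)=\tanh(\rho^0/\varepsilon). \tag{1.1}
$$
The $B^j$ are independent Brownian motions. The function $\rho^0$ is smooth, negative in $\mathcal V_0$ and positive outside $\overline{\mathcal V_0}$. It equals the signed distance near $\partial\mathcal V_0$ and satisfies $|\nabla\rho^0|\le1$. The noise is taken from the following class.

**Assumption 1.1.** For $\alpha\in(0,1]$ and $A\ge1$, we write $\sigma\in\mathcal N(\alpha,A)$ if $\sigma=(\sigma_j):\mathbb T^d\to\ell^2$ has these properties.

1. Regularity: $|\sigma(x)-\sigma(y)|\le A|x-y|^\alpha$.
2. Constant variance: $|\sigma(x)|^2\equiv a$, with $a\le 2-A^{-1}$.
3. Non-degeneracy: some $\mathbf e\in\ell^2$ with $|\mathbf e|\le A$ satisfies $\mathbf e\cdot\sigma(x)\ge1$ for all $x$.

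This includes every stationary Gaussian noise whose spatial covariance $Q$ satisfies $Q(0)<2$, $Q(0)-Q(x)\lesssim|x|^{2\alpha}$ and $\int Q>0$. In Itô form, the reaction term of (1.1) is $(2-a)\varepsilon^{-2}u(1-u^2)$, so $a<2$ says exactly that this term is bistable. After multiplying $\varepsilon$ and $\sigma$ by a constant, an Itô equation with reaction $\varepsilon^{-2}u(1-u^2)$ and noise of *any* constant variance takes the form (1.1) with $a<2$.

The expected limit is the stochastic mean curvature flow
$$
V\,dt=-H\,dt-\sum_j\sigma_j(x)\circ dB^j, \tag{1.2}
$$
where $V$ and $H$ are the outward normal velocity and the mean curvature of the boundary of the phase $-1$.

Without noise, convergence to mean curvature flow for all times is due to Evans, Soner and Souganidis [ESS92]; see [ADM12] for quantitative results past singularities. For an additive noise that is constant in space and mollified in time, the limit was obtained for short times in [Fun99, Web10] and for all times in [LS19]. An additive white noise of size $\varepsilon^{-1}$ destabilises the two phases [LS19], which is why the noise in (1.1) vanishes at $\pm1$. Fronts with multiplicative noise were analysed formally in [RRC02].

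Much less is known when the noise depends on space. Röger and Weber [RW13] proved tightness for transport noise. Yokoyama [Yok18] solved a modified planar flow locally in time, and recorded the sharp interface limit under a $Q$-Wiener forcing as open. Wu and Zhang [WZ26] constructed martingale solutions of a related graph equation with finitely many smooth modes. The closest work, and our starting point, is that of Xu and Zhou [XZ26]. For finitely many smooth $\sigma_j$, they construct (1.2) and its anisotropic versions up to a short random time. They also derive these flows, on that interval, from an Allen–Cahn equation with nonlinear diffusion and time-mollified additive noise.

Two questions remain after [XZ26]: whether the limit survives singularities, and how rough in space the noise may be. The following theorems address both for (1.1).

**Theorem 1.2.** *Let $\alpha\in(\frac12,1]$ and $0<\theta<\min\{\frac{2\alpha-1}4,\frac1{10}\}$. For every $\sigma\in\mathcal N(\alpha,A)$ there are disjoint, adapted, random open sets $\mathcal O^\pm\subset[0,\infty)\times\mathbb T^d$ such that $\chi^\sigma=\mathbf 1_{\mathcal O^+}-\mathbf 1_{\mathcal O^-}$ has the following properties for every $T>0$.*

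*(i) For each $t$, almost surely $|\chi^\sigma_t|=1$ almost everywhere. Moreover,*
$$
\sup_{t\le T}\mathbb E\|u_\varepsilon(t)-\chi^\sigma_t\|_{L^1}\le C\varepsilon^\theta .
$$

*(ii) For $\sigma,\tilde\sigma\in\mathcal N(\alpha,A)$,*
$$
\sup_{t\le T}\mathbb E\|\chi^\sigma_t-\chi^{\tilde\sigma}_t\|_{L^1}\le C\|\sigma-\tilde\sigma\|_\infty^{\theta/2}.
$$

*(iii) If $\sigma$ is smooth, then $\chi^\sigma$ agrees with any classical solution of (1.2) starting from $\mathcal V_0$, for as long as that solution exists. It also satisfies the avoidance principle against classical solutions started at any later time.*

*The constant $C$ depends only on $d,\alpha,A,\theta,T$ and $\rho^0$.*

Every $\sigma\in\mathcal N(\alpha,A)$ is a uniform limit of smooth elements of $\mathcal N(\alpha,4A)$, obtained by mollifying and normalising. So by (ii), $\chi^\sigma$ is the unique continuous extension of the flows in (iii). We take this as the meaning of (1.2) for rough $\sigma$. The exponent $\frac12$ cannot be lowered.

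**Theorem 1.3.** *Let $\alpha\in(0,\frac12)$. There are $A$, a slab $\mathcal V_0$, constants $t,c>0$, and a uniformly convergent sequence of smooth stationary noises $\sigma^n\in\mathcal N(\alpha,A)$ such that*
$$
\inf_n\mathbb E\|\chi_t^{\sigma^{2n}}-\chi_t^{\sigma^n}\|_{L^1}\ge 2c,\qquad \inf_{\varepsilon>0}\sup_n\mathbb E\|u^{\sigma^n}_\varepsilon(t)-\chi_t^{\sigma^n}\|_{L^1}\ge c .
$$

Parts (i) and (ii) of Theorem 1.2 are proved in Section 3.2, and Proposition 4.1 is the precise form of (iii). We know of no earlier sharp interface limit to (1.2) that holds past singularities with space-dependent noise, even for smooth $\sigma$. The Hölder range has no deterministic counterpart, since a flat front under a Hölder forcing already solves an ODE without uniqueness.

We do not treat the endpoint $\alpha=\frac12$, variances $a\ge2$, or the nonlinear diffusion of [XZ26]. Nor do we claim that avoidance alone characterises the limit. Theorem 1.3 does not exclude convergence in law, or a lower threshold for special noises.

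### Notation

We write $g(v)=1-v^2$, and $\sigma\cdot dB$ for the Itô differential $\sum_j\sigma_jdB^j$. The mollification of $\sigma$ at scale $\delta$ by a non-negative, compactly supported kernel is $\sigma_\delta$. We fix a smooth $\vartheta:\mathbb R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $(-2,2)$. The time-$t$ section of a set $\mathcal O$ is $\mathcal O_t$.

Except in Section 4.2, $\alpha,A,\theta,T$ are as in Theorem 1.2 and $\delta$ is a sufficiently small parameter. Constants never depend on $\delta$ or $\varepsilon$.

* An event holds *with overwhelming probability* (w.o.p.) if its complement has probability $O(\delta^L)$ for every $L$.
* We write $u\preceq v$ if, for every $L$, w.o.p. $u\le v+\delta^L$ on $[0,T]\times\mathbb T^d$.
* A random variable $X$ is *moderate* if, for some $N$, $(\mathbb E|X|^k)^{1/k}\le C_k\delta^{-N}$ for all $k$. Then $|X|\le\delta^{-N-1}$ w.o.p.

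### Organisation of the article

Section 2 explains the strategy and states the monotonicity theorem. Section 3 uses it to build sub- and super-solutions and to construct the limit. Section 4 identifies the limit and proves Theorem 1.3. The monotonicity theorem is proved in Section 5, and two auxiliary lemmas are proved in the appendices.

## 2 Main strategy and the monotonicity theorem

### 2.1 The phase equation and the main difficulty

We use the classical substitution $u=\tanh(z/\varepsilon)$, as in [BSS93]. For an adapted $\ell^2$-valued coefficient $\varsigma(t,x)$ and a drift $\lambda$, consider
$$
dz=\Big(\Delta z-\frac2\varepsilon u\,(|\nabla z|^2-1)+\lambda\Big)dt+\varsigma\cdot dB,\qquad z(0)=z^0, \tag{2.1}
$$
and write $u=U[\varepsilon,\varsigma,\lambda,z^0]$. By Itô's formula,
$$
du=(\Delta u+F(u))\,dt+\varepsilon^{-1}g(u)\,\varsigma\cdot dB,\qquad F(v)=\frac{2-|\varsigma|^2}{\varepsilon^2}\,v\,g(v)+\frac\lambda\varepsilon\, g(v). \tag{2.2}
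$$
Equation (1.1) is the case $\varsigma=\sigma$, $\lambda=0$. We use two standard facts.

* If $\varsigma$ is smooth in $x$, then $z-\int\varsigma\cdot dB$ solves a classical parabolic equation pathwise. By the maximum principle, $U$ is non-decreasing in $\lambda=\lambda(t,x)$ and in $z^0$.
* Extended by zero outside $[-1,1]$, the nonlinearities in (2.2) are Lipschitz. So for bounded $\varsigma$ there is a unique continuous mild solution, and this defines $u_\varepsilon$. For fixed $\varepsilon$, the Itô isometry and Gronwall's lemma show that it depends continuously, in the norm $\sup_{t,x}(\mathbb E|\cdot|^2)^{1/2}$, on $(\varsigma,\lambda,u(0))$ in the uniform norm.

To see where $\frac12$ comes from, take two flat fronts driven by $\sigma_\delta$ and $\sigma_{\delta/2}$, at distance $r\ge\delta$. Their gap is a martingale whose quadratic variation grows at rate at most $Cr^2\delta^{2\alpha-2}$. A Gronwall argument would lose the factor $\exp(C\delta^{2\alpha-2})$. However, a drift $\ell$ keeps the gap open as soon as $\ell\gg r\delta^{2\alpha-2}$. For $r$ close to $\delta$ this costs about $\delta^{2\alpha-1}$, which is summable over dyadic $\delta$ exactly when $\alpha>\frac12$. This is the exponent of Yamada and Watanabe [YW71].

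The difficulty is to retain this martingale cancellation for interfaces with no known regularity, whose closest points jump in time. In addition, the noise in (1.1) is as strong as the reaction term on the scale of the transition layer.

### 2.2 Main strategy

We compare Allen–Cahn equations directly with one another. The width and the noise are changed in many tiny steps, and each step reduces to finding a positive subsolution of the linearised equation. Its leading part is a multiple of $1+|\nabla z|^2$. This term gains $|\nabla^2z|^2$ in the linearised equation, so high curvature helps.

A correction absorbs the martingale terms. We bound it in a weighted $L^p$ space, with a weight that depends on the variance $a$. Gradient-dependent energies were used in a related way in [DHR21], for graphs and spatially constant noise.

This traps every $u_\varepsilon$ with $\varepsilon\le\delta/2$ between two solutions of width $\delta$. Those two are close by the Cameron–Martin theorem. Combining comparison with a change of measure is a known device for SPDEs [GP93]. That noise can prevent fattening was shown in examples in [DLN01, SY04].

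### 2.3 Monotonicity in the width and in the noise

**Definition 2.1.** A progressively measurable $\varsigma$ is *$\delta$-admissible* (for $\sigma$) if $|\nabla^k\varsigma|\le C_k\delta^{-k}$ for all $k$, and
$$
|\varsigma-\sigma|+\delta|\nabla\varsigma|\le\delta^{\frac12+2\theta},\qquad |\sigma\cdot(\varsigma-\sigma)|+\delta|\sigma\cdot\nabla\varsigma|\le\delta^{1+4\theta}.
$$
An initial datum $z^0$ is *admissible* if it is measurable at the initial time, $|\nabla z^0|\le1$, and each $C^k$ norm of $z^0$ is bounded by a deterministic constant.

Admissible coefficients form a convex set. Constant variance gives
$$
\sigma(x)\cdot(\sigma(y)-\sigma(x))=-\tfrac12|\sigma(y)-\sigma(x)|^2. \tag{2.3}
$$
So for $\varsigma=\sigma_\delta$ or $\sigma_{2\delta}$, the two expressions in Definition 2.1 are $O(\delta^\alpha)$ and $O(\delta^{2\alpha})$. These coefficients are therefore $\delta$-admissible. So are the same mollifications of any $\tilde\sigma$ with $\|\tilde\sigma-\sigma\|_\infty\lesssim\delta^2$.

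The next two lemmas are proved in Appendices A and B.

**Lemma 2.2.** *Let $\delta\le\varepsilon\le1$, let $\varsigma$ and $z^0$ be admissible, and let $\lambda=\lambda(t)$ be deterministic with $\varepsilon|\lambda|\le\frac1{8A}$. Then (2.1) has a unique solution on $[0,T]$, and $\|z\|_{C^{1/3}_tC^k_x}$ is moderate for every $k$.*

**Lemma 2.3.** *Let $u=U[\varepsilon,\varsigma,\lambda,z^0]$ be as in Lemma 2.2. For all $N,L$ there is $K$ with the following property. Let $t_*$ be deterministic, $\tau\in[t_*,T]$ a stopping time, and $\mathcal E$ an event measurable at time $t_*$. Let $\underline u$ be adapted, continuous, smooth in $x$ and $[-1,1]$-valued. Suppose that on $\mathcal E$, for $t\in[t_*,\tau]$,*
$$
d\underline u=(\Delta\underline u+F(\underline u)+e_1)\,dt+(\varepsilon^{-1}g(\underline u)\varsigma+e_2)\cdot dB,
$$
$$
e_1\le-\delta^Ng(\underline u)+\delta^K,\qquad|e_2|\le\delta^K,\qquad|\nabla\underline u|\le\delta^{-N},\qquad\underline u(t_*)\le u(t_*)+\delta^K .
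$$
*Then $\underline u\le u+\delta^L$ on $[t_*,\tau]\times\mathbb T^d$, on $\mathcal E$ outside an event of probability $O(\delta^L)$. The symmetric statement holds for super-solutions.*

In particular, $\underline u$ may be another solution with the same $\varepsilon,\varsigma$ and a drift smaller by a power of $\delta$. One then stops when the gradient bound from Lemma 2.2 fails.

**Theorem 2.4 (Monotonicity).** *Let $\varsigma_0,\varsigma_1$ be $\delta$-admissible, let $z^0$ be admissible, and let $\lambda_0\in[-1,1]$. Assume that*
$$
\text{(a) }\ \delta\le\varepsilon_0=\varepsilon_1\le\tfrac1{16A},\qquad\text{or}\qquad\text{(b) }\ \varepsilon_0,\varepsilon_1\in[\delta,2\delta].
$$
*Then, uniformly over these data,*
$$
u_0:=U[\varepsilon_0,\varsigma_0,\lambda_0,z^0]\ \preceq\ u_1:=U[\varepsilon_1,\varsigma_1,\lambda_0+\delta^{2\theta},z^0+2\delta^{1-\theta}].
$$
*In case (b), for every $L$, w.o.p. $u_1\ge1-\delta^L$ on $\{u_0\ge-\frac12\}$.*

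These statements hold equally for solutions started at a deterministic positive time.

## 3 Construction of the stochastic curvature flow

### 3.1 Sub- and super-solutions

Put $C_0=2/(1-2^{-2\theta})$, so that $C_0>3$, and define
$$
u_\delta^\pm=U\big[\delta,\ \sigma_\delta,\ \pm C_0\delta^{2\theta},\ \rho^0\pm C_0\delta^{1-\theta}\big].
$$
Then $u_\delta^-\le u_\delta^+$. A tilde marks objects built from $\tilde\sigma$ in place of $\sigma$.

**Lemma 3.1.** *Let $\tilde\sigma\in\mathcal N(\alpha,A)$ with $\|\tilde\sigma-\sigma\|_\infty\le\delta^2$, and let $\varepsilon\le\delta/2$. For every $L$, w.o.p. (uniformly in $\varepsilon$ and $\tilde\sigma$),*
$$
\min\{\tilde u^-_{\delta/2},\tilde u_\varepsilon\}\ge1-\delta^L\ \text{ on }\{u^-_\delta\ge-\tfrac12\},\qquad
\max\{\tilde u^+_{\delta/2},\tilde u_\varepsilon\}\le-1+\delta^L\ \text{ on }\{u^+_\delta\le\tfrac12\}.
$$

*Proof.* By the symmetry $(u,B)\mapsto(-u,-B)$ it suffices to prove the first claim. Set $\delta_j=2^{-j}\delta$, $\varepsilon_j=\max\{\delta_j,\varepsilon\}$, $v_0=u_\delta^-$, and
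$$
v_j=U\big[\varepsilon_j,\ \tilde\sigma_{\delta_j},\ -C_0\delta_j^{2\theta},\ \rho^0-C_0\delta_j^{1-\theta}\big],\qquad j\ge1 .
$$
From $v_{j-1}$ to $v_j$, the drift increases by at least $\delta_j^{2\theta}$ and the initial phase by at least $2\delta_j^{1-\theta}$. Both coefficients are $\delta_j$-admissible for $\tilde\sigma$, and the widths satisfy (a) or (b) at scale $\delta_j$.

By Theorem 2.4 and the maximum principle, $v_{j-1}\le v_j+\delta_j^L$ outside an event of probability $O(\delta_j^L)$. Both the errors and the probabilities are summable. The first step falls under (b), so $v_1=\tilde u^-_{\delta/2}\ge1-\delta_1^L$ on $\{v_0\ge-\frac12\}$ w.o.p. Hence w.o.p. all $v_j$ with $j\ge1$ are at least $1-\delta^L$ on that set.

Finally, $v_j\to\tilde u_\varepsilon$ in probability at every point. Along a subsequence the convergence is almost sure on a countable dense set. By continuity, w.o.p. $\tilde u_\varepsilon\ge v_1-\sum_{j\ge2}\delta_j^L$ everywhere, which gives the claim. ∎

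**Lemma 3.2.** $\ \sup_{t\le T}\mathbb E\|u_\delta^+(t)-u_\delta^-(t)\|_{L^1}\lesssim\delta^\theta$.

*Proof.* We first trade the shift of the initial datum for a drift. Let $r=\delta^{1-\theta}$, $t_0=\delta^{2-4\theta}$ and $W=\sigma_\delta\cdot B$. We have $|\nabla^k\sigma_\delta|\lesssim\delta^{\alpha-k}$ for $k\ge1$, and $\alpha-2\theta>\frac12$. Gaussian bounds therefore give, w.o.p.,
$$
|W|+|\nabla W|+\delta|\nabla^2W|\le\delta^{1/2}\qquad\text{for }t\le t_0 .
$$
We stop when this fails. For a function $c(t)$ with $|c|\le2$, put
$$
Y_c=\tanh\big((\rho^0+W+C_0rc(t))/\delta\big).
$$
In a fixed neighbourhood of $\partial\mathcal V_0$ we have $|\nabla\rho^0|=1$. There $Y_c$ solves (2.2) with width $\delta$, coefficient $\sigma_\delta$ and drift $C_0rc'+O(\delta^{-1/2})$. Elsewhere $g(Y_c)$, and hence every error term, is exponentially small. Note that $\delta^{-1/2}\ll r/t_0\ll\delta^{-1}$.

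Lemma 2.3 with $c(t)=\pm(1+t/t_0)$ gives $Y_{-2}\preceq u^-_\delta\le u_\delta^+\preceq Y_2$ on $[0,t_0]$. Since $\|Y_2-Y_{-2}\|_{L^1}\lesssim\delta^{1/2}$, the claim follows for $t\le t_0$.

Define $\hat u$ like $u_\delta^-$, but with the additional drift
$$
k(t)=4C_0\frac r{t_0}\mathbf 1_{t\le t_0}+3C_0\delta^{2\theta}\mathbf 1_{t>t_0},\qquad\text{so that}\qquad\int_0^Tk^2\,dt\lesssim\delta^{2\theta}.
$$
Lemma 2.3 with $c(t)=-1+3t/t_0$ gives $u_\delta^+(t_0)\preceq Y_2(t_0)\preceq\hat u(t_0)$. Applied again from time $t_0$, it gives $u_\delta^+\preceq\hat u$ on $[t_0,T]$.

Replacing $B$ by $B'=B+\mathbf e\int_0^\cdot k$ adds the drift $k\,\mathbf e\cdot\sigma_\delta\ge k$. Hence $\hat u\le u_\delta^-[B']$. By the Cameron–Martin theorem and Pinsker's inequality, the laws of $B$ and $B'$ are at total variation distance $O(\delta^\theta)$. Thus $\mathbb Eu_\delta^+(t,x)\le\mathbb Eu_\delta^-(t,x)+C\delta^\theta$ for $t\ge t_0$. Since $u_\delta^-\le u_\delta^+$, this is the claim. ∎

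### 3.2 Convergence – proof of Theorem 1.2 (i) and (ii)

Define
$$
\mathcal O^+=\liminf_{k\to\infty}\{u^-_{2^{-k}}>0\},\qquad\mathcal O^-=\liminf_{k\to\infty}\{u^+_{2^{-k}}<0\}.
$$
By Lemma 3.1 with $\tilde\sigma=\sigma$ and Borel–Cantelli, almost surely both sequences of sets are eventually increasing on each bounded time interval. So $\mathcal O^\pm$ are open. For the same reason $u_{2^{-k}}\to\pm1$ locally uniformly on $\mathcal O^\pm$, so the two sets are disjoint.

Let $\delta$ be dyadic, $\varepsilon\le\delta/2$ and $\|\tilde\sigma-\sigma\|_\infty\le\delta^2$. Apply Lemma 3.1 at scale $\delta$, and then at all smaller dyadic scales for each of the two noises. It follows that w.o.p.
$$
\{u_\delta^-\ge-\tfrac12\}\subset\mathcal O^+\cap\tilde{\mathcal O}^+,\qquad\{u_\delta^+\le\tfrac12\}\subset\mathcal O^-\cap\tilde{\mathcal O}^-.
$$
Let $\mathcal B=\{u_\delta^-<-\frac12,\ u_\delta^+>\frac12\}$. Outside $\mathcal B$, w.o.p. $\chi^\sigma=\chi^{\tilde\sigma}\in\{\pm1\}$ and $|u_\varepsilon-\chi^\sigma|\le\delta$. By Lemma 3.2, $\mathbb E|\mathcal B_t|\lesssim\delta^\theta$.

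Letting $\delta\to0$ shows that $|\chi_t^\sigma|=1$ almost everywhere. The choice $\delta\asymp\varepsilon$ gives (i), and $\delta\asymp\|\sigma-\tilde\sigma\|_\infty^{1/2}$ gives (ii). When these quantities are not small, the bounds are trivial. ∎

## 4 Interpretation of the limit and optimality of the exponent

### 4.1 Classical solutions – proof of Theorem 1.2 (iii)

Let $\sigma$ be smooth. We use the signed distance formulation of [XZ26]. A *classical solution* of (1.2) on $[t_*,\tau]$, with $t_*$ deterministic and $\tau\le T$ a stopping time, is an adapted family of smooth open sets whose signed distance $\rho$, negative inside, solves
$$
d\rho=\operatorname{tr}\big(\nabla^2\rho\,(\mathrm{id}-\rho\nabla^2\rho)^{-1}\big)dt+\sum_j\sigma_j(\pi)\circ dB^j,\qquad\pi=x-\rho\nabla\rho, \tag{4.1}
$$
in a tube $\{|\rho|<2d_*\}$. All spatial derivatives of $\rho$ are required to be continuous and bounded there. By localisation we may take $d_*$ and these bounds to be deterministic, with $|\rho\nabla^2\rho|\le\frac12$.

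Part (b) below is the avoidance property by which weak set flows are defined [Ilm94].

**Proposition 4.1.** *Consider the assertion*
$$
\{\rho_t>0\}\cap\mathcal O_t^-=\emptyset\quad\text{for all }t\in[t_*,\tau]. \tag{4.2}
$$
*(a) It holds almost surely if $t_*=0$ and the initial set is $\mathcal V_0$.*

*(b) For any $t_*$, it holds almost surely on the event that $\{\rho_{t_*}\ge0\}\subset\mathcal O^+_{t_*}$.*

*The same is true with all signs reversed. In case (a), for each $t$, almost surely on $\{t\le\tau\}$ we have $\chi_t^\sigma=\operatorname{sign}\rho_t$ almost everywhere.*

*Proof.* The martingale part of $\pi$ has coefficients $-\sigma_j(\pi)\nabla\rho+O(\rho)$, and $\sum_j\sigma_j\nabla\sigma_j=0$. So the Itô form of (4.1) is
$$
d\rho=(\Delta\rho+O(\rho))\,dt+\sigma(\pi)\cdot dB .
$$
Let $\hat\rho=\Theta(\rho)$, where $\Theta$ is smooth and odd, $0\le\Theta'\le1$, $\Theta$ is the identity near $0$, and $\Theta'=0$ outside $[-d_*,d_*]$. Put
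$$
\varsigma=\sigma+\mathbf 1_{t\le\tau}\,\vartheta(\rho/\delta^{9/10})\,(\sigma(\pi)-\sigma).
$$
By (2.3) and $\sum_j\sigma_j\nabla\sigma_j=0$, the two expressions in Definition 2.1 are $O(\delta^{9/10})$ and $O(\delta^{9/5})$. So $\varsigma$ is $\delta$-admissible.

On $\{|\rho|\le\delta^{9/10}\}$, the function $\underline u=\tanh(\hat\rho/\delta)$ solves (2.2) with width $\delta$, coefficient $\varsigma$ and drift $O(\delta^{9/10})$. Elsewhere all errors are exponentially small. Lemma 2.3 and Theorem 2.4, started at $t_*$, give on $[t_*,\tau]$
$$
\underline u\ \preceq\ U[\delta,\varsigma,\delta^{2\theta},\hat\rho_{t_*}]\ \preceq\ v:=U[\delta,\sigma_\delta,2\delta^{2\theta},\hat\rho_{t_*}+2\delta^{1-\theta}].
$$
Since $C_0>3$, Lemma 2.3 compares $v$ with $u_\delta^+$ on the event $\mathcal E_\delta=\{v(t_*)\le u^+_\delta(t_*)+\delta^K\}$, for a suitable $K$.

In case (a), $\mathcal E_\delta$ is certain for small $\delta$. In case (b), compactness and Lemma 3.1 show that almost surely, for all small dyadic $\delta$, we have $u^+_\delta(t_*)\ge u_\delta^-(t_*)\ge1-\delta^K$ on a fixed neighbourhood of $\{\rho_{t_*}\ge0\}$. Outside this neighbourhood $v(t_*)$ is exponentially close to $-1$. So $\mathcal E_\delta$ occurs for all small dyadic $\delta$.

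In both cases, Borel–Cantelli gives $u_\delta^+\ge\underline u-3\delta$ on $[t_*,\tau]$ for all small dyadic $\delta$. This implies (4.2). The last assertion follows because $|\chi^\sigma_t|=1$ almost everywhere. ∎

### 4.2 Failure below one half – proof of Theorem 1.3

The mechanism is the one known for one-dimensional Brownian flows [LJR02, WW04]. Choose $c_0>0$ with $c_0^2\sum_{k\ge1}k^{-1-2\alpha}=\frac12$. Let $\sigma^n$ have the components
$$
1,\qquad c_0k^{-\frac12-\alpha}\cos(2\pi kx_1),\qquad c_0k^{-\frac12-\alpha}\sin(2\pi kx_1),\qquad 1\le k\le n,
$$
with zeros for $k>n$. These noises are smooth, converge uniformly, and lie in a single class $\mathcal N(\alpha,A)$. Theorem 1.2 applies to each of them with Hölder exponent $1$.

Take $\mathcal V_0=\{\frac14<x_1<\frac34\}$. The slab $\{X^n<x_1<Y^n\}$ with
$$
dX^n=\sigma^n(X^n)\cdot dB,\qquad dY^n=-\sigma^n(Y^n)\cdot dB
$$
is a classical solution. Let $\tau\le1$ be the first time one of $X^n,Y^n,X^{2n},Y^{2n}$ has moved by $\frac1{16}$. Each is a Brownian motion of variance at most $\frac32$, so $\mathbb P(\tau\le t)=o(t)$ uniformly in $n$.

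Before $\tau$, the martingale $D=X^{2n}-X^n$ satisfies $|D|\le\frac18$ and
$$
\frac{d\langle D\rangle}{dt}=4c_0^2\sum_{k\le n}\frac{\sin^2(\pi kD)}{k^{1+2\alpha}}+c_0^2\sum_{n<k\le2n}\frac1{k^{1+2\alpha}}\gtrsim(|D|\vee n^{-1})^{2\alpha}.
$$
For $|D|\ge1/n$, this follows by keeping the terms with $\frac14\le k|D|\le\frac12$.

Let $\varphi(0)=\varphi'(0)=0$ and $\varphi''(y)=(|y|\vee n^{-1})^{-2\alpha}$. Since $2\alpha<1$, we have $\varphi(y)\le C|y|$ on $[-1,1]$ uniformly in $n$. Itô's formula gives
$$
\mathbb E|D_{t\wedge\tau}|\gtrsim\mathbb E\varphi(D_{t\wedge\tau})\gtrsim\mathbb E(t\wedge\tau).
$$
Hence, for a small fixed $t$, $\mathbb E[|D_t|\mathbf 1_{t<\tau}]\ge c>0$ for all $n$. By Proposition 4.1, $\|\chi_t^{\sigma^{2n}}-\chi_t^{\sigma^n}\|_{L^1}\ge2|D_t|$ on $\{t<\tau\}$. This proves the first inequality.

For fixed $\varepsilon$, $\mathbb E\|u_\varepsilon^{\sigma^{2n}}(t)-u_\varepsilon^{\sigma^n}(t)\|_{L^1}\to0$ as $n\to\infty$. The second inequality then follows from the triangle inequality. ∎

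## 5 Monotonicity – proof of Theorem 2.4

### 5.1 Reduction and some preliminary identities

For $s\in[0,1]$, define $\varepsilon_s^{-1}$ and $\varsigma_s$ by linear interpolation. Set $\lambda_s=\lambda_0+s\delta^{2\theta}$ and
$$
u_s=U[\varepsilon_s,\varsigma_s,\lambda_s,z^0+2s\delta^{1-\theta}].
$$
Let $h^{-1}=\lceil\delta^{-N_0}\rceil$, where $N_0$ is chosen in Section 5.3. We will show that, uniformly in $s\le1-h$,
$$
u_s+\frac h8\,\frac{\delta^{1-\theta}}{\varepsilon_s}\,g(u_s)\ \preceq\ u_{s+h}. \tag{5.1}
$$
In this section the exponent $N$ may change from line to line. It never depends on $N_0$, or on the parameters $K,L,p$ below.

Fix $s$ and write $\varepsilon=\varepsilon_s$, $\varsigma=\varsigma_s$, $u=u_s$. Divide $x$, $z$ and $B$ by $\varepsilon$, and $t$ by $\varepsilon^2$. In the new variables $u=\tanh z$, and
$$
dz=(\Delta z-2uq+\lambda)\,dt+\varsigma\cdot dB,\qquad q:=|\nabla z|^2-1,\qquad\lambda:=\varepsilon\lambda_s .
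$$
Write $\kappa=\varepsilon_s/\varepsilon_{s+h}=1+hb$. Then $|b|\le1$, and $b=0$ in case (a). Put
$$
r=\delta^{1-\theta}/\varepsilon,\qquad\ell=\varepsilon\delta^{2\theta},\qquad\mu=\ell/r=\varepsilon^2\delta^{3\theta-1},\qquad\zeta=\kappa(\varsigma_1-\varsigma_0),\qquad\nu=\delta^\theta .
$$
The function $Z=\operatorname{artanh}u_{s+h}$ starts from $\kappa(z(0)+2hr)$ and solves
$$
dZ=\big(\Delta Z-2\tanh Z\,(|\nabla Z|^2-\kappa^2)+\kappa(\lambda+h\ell)\big)dt+\big(\varsigma+h(b\varsigma+\zeta)\big)\cdot dB. \tag{5.2}
$$
Admissibility and $\delta\le\varepsilon$ give, in the new variables,
$$
|\nabla\varsigma|^2+\frac{|\zeta|^2}{r^2}+\frac{|\varsigma\cdot\zeta|}r+\lambda^2\lesssim\nu\mu,\qquad
\big||\varsigma|^2-a\big|+|\varsigma\cdot\nabla\varsigma|\lesssim\nu(\mu\wedge1),\qquad\frac{|b|}r\lesssim\nu. \tag{5.3}
$$
Indeed, the first group is $O(\varepsilon^2\delta^{4\theta-1})$ and the second is $O(\varepsilon\delta^{4\theta})$. If $b\ne0$, then $r\ge\frac12\delta^{-\theta}$.

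We abbreviate $g=g(u)$ and introduce
$$
m=1+\tfrac q2,\qquad G=|\nabla^2z|^2+gq^2,\qquad E=\mu+G+q^2,\qquad\eta=\sum_i\partial_iz\,\partial_i\varsigma .
$$
Then $\frac12\le m\le2+q^2$ and $|\nabla z|^2\le2m$. By (5.3),
$$
|\eta|^2\lesssim\nu\mu m,\qquad|\varsigma\cdot\eta|+m\big||\varsigma|^2-a\big|\lesssim\nu E. \tag{5.4}
$$
The linearisation of the equation for $z$ is
$$
\mathcal P\psi:=d\psi-(\mathcal L\psi-2gq\psi)\,dt,\qquad\mathcal L=\Delta-4u\nabla z\cdot\nabla .
$$
Itô's formula gives $dz-\mathcal Lz\,dt=(4um+\lambda)\,dt+\varsigma\cdot dB$, and
$$
dm-\mathcal Lm\,dt=\big(-|\nabla^2z|^2-2gq(1+q)+\tfrac12|\nabla\varsigma|^2\big)dt+\eta\cdot dB .
$$
Consequently
$$
\mathcal Pm=\big(-G+\tfrac12|\nabla\varsigma|^2\big)dt+\eta\cdot dB, \tag{5.5}
$$
$$
\mathcal P(zm)=z\,\mathcal Pm+\big(4um^2+\lambda m-\nabla z\cdot\nabla q+\varsigma\cdot\eta\big)dt+m\,\varsigma\cdot dB. \tag{5.6}
$$

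Let $\beta=a/2<1$ and $\gamma=4/(1+\beta)\in[2,4]$. Our weight is $w=(\cosh z)^{-\gamma}$. It is the invariant density of $(1+\beta)\partial_z^2-4\tanh z\,\partial_z$, where $\beta$ accounts for the Brownian motion of the layer. With primes denoting derivatives in $z$,
$$
(1+\beta)w'=-4uw,\qquad w''=(\gamma^2u^2-\gamma g)w. \tag{5.7}
$$

**Lemma 5.1.** *There is $C_d$ such that for all smooth functions $z,\phi$ on a torus,*
$$
\int m\phi^2\big(w'\Delta z+\tfrac12w''q\big)\le\int w\Big(3m|\nabla\phi|^2+\big(C_dG-\tfrac1{10}q^2\big)\phi^2\Big).
$$

*Proof.* Let $X=\frac12w'q\nabla z+w(\Delta z\,\nabla z-\nabla^2z\,\nabla z)$. The terms containing $\nabla z\cdot\nabla q$ cancel in its divergence:
$$
\operatorname{div}X=\tfrac12w''q(1+q)+w'\big(1+\tfrac32q\big)\Delta z+w\big((\Delta z)^2-|\nabla^2z|^2\big).
$$
Therefore, by (5.7) and Young's inequality,
$$
\begin{aligned}
m\big(w'\Delta z+\tfrac12w''q\big)-\operatorname{div}X&=-\tfrac14w''q^2-w'q\Delta z-w\big((\Delta z)^2-|\nabla^2z|^2\big)\\
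&\le w\big(-\tfrac9{40}\gamma^2u^2q^2+CG\big).
\end{aligned}
$$
Also $|X|\le w\sqrt{2m}\,(\frac12\gamma|uq|+C|\nabla^2z|)$. Integrating by parts,
$$
\int\phi^2\operatorname{div}X\le\int\Big(3wm|\nabla\phi|^2+\frac{\phi^2|X|^2}{3wm}\Big)\le\int w\Big(3m|\nabla\phi|^2+\big(\tfrac15\gamma^2u^2q^2+CG\big)\phi^2\Big).
$$
Adding the two bounds leaves $-\frac1{40}\gamma^2u^2q^2\le-\frac1{10}q^2+\frac1{10}gq^2$, and the last term is bounded by $G$. ∎

### 5.2 A positive subsolution of the linearised equation

Let $\hat z=z\,\vartheta(\delta^{\theta/2}z)$, so that $|b\hat z|\le r/4$. Define
$$
S=b\big(\nabla z\cdot\nabla q-4uq-uq^2-\tfrac12\lambda q-\varsigma\cdot\eta\big),\qquad\Xi=\zeta-\tfrac12bq\,\varsigma-(r+b\hat z)\eta .
$$
Let $\xi$ solve the linear equation
$$
\mathcal P\xi=\Big(S-\frac{\mu+2G}m\,\xi\Big)dt+\Xi\cdot dB,\qquad\xi(0)=0. \tag{5.8}
$$
The noise is additive, so $\xi-\int\Xi\cdot dB$ is obtained pathwise from a linear parabolic equation. It is adapted and smooth in $x$. Set
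$$
\omega=\frac\xi{rm},\qquad\psi=m(r+bz)+\xi .
$$
By (5.5), (5.6) and (5.8), on $\{|z|<\delta^{-\theta/2}\}$ we have
$$
\mathcal P\psi=\Big(4bu+b\lambda-(r+bz)\big(G-\tfrac12|\nabla\varsigma|^2\big)-r\omega(\mu+2G)\Big)dt+(b\varsigma+\zeta)\cdot dB .
$$
If also $|\omega|\le\frac14$, the terms in $G$ have a non-positive sum. Using (5.3) and $r\mu=\ell$, we then get
$$
\psi\ge\frac r4,\qquad\mathcal P\psi\le\Big(4bu+b\lambda+\frac\ell2\Big)dt+(b\varsigma+\zeta)\cdot dB. \tag{5.9}
$$
The second inequality compares drifts; the martingale parts are equal. It remains to show that $\omega$ is small near the interface.

**Proposition 5.2.** *For every sufficiently large even $p$, $\ \sup_t\mathbb E\int wm\,\omega^p\le C_p\,\delta^{\theta p/2-N}$.*

*Proof.* The function $\Psi=m\omega^p$ is homogeneous of degree one in $(\xi,m)$, with $\Psi_\xi=\frac pr\omega^{p-1}$ and $\Psi_m=-(p-1)\omega^p$. Hence
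$$
\mathcal P\Psi=\Psi_\xi\mathcal P\xi+\Psi_m\mathcal Pm+p(p-1)\omega^{p-2}\Big(\frac1{2m}\Big|\frac\Xi r-\omega\eta\Big|^2-m|\nabla\omega|^2\Big)dt .
$$
By (5.7), the adjoint of $\mathcal L$ satisfies $\mathcal L^*w=-\beta\big(w'\Delta z+w''(1+q)\big)$, and $2(gw+uw')=-\frac{1+\beta}2w''$. It follows that
$$
\mathcal L^*w-2gqw+w'(\Delta z-2uq)+\beta w''=(1-\beta)\big(w'\Delta z+\tfrac12w''q\big).
$$
Put $\phi=\omega^{p/2}$ and apply Itô's product rule. After discarding the non-positive term $\frac12w\Psi_m|\nabla\varsigma|^2$, the drift of $\int w\Psi$ is at most
$$
-\int w\Big(\frac{4(p-1)}p\,m|\nabla\phi|^2+\big(p\mu+(p+1)G\big)\phi^2\Big)+J_1+J_2+J_3+J_4, \tag{5.10}
$$
where
$$
\begin{aligned}
J_1&=(1-\beta)\int m\phi^2\big(w'\Delta z+\tfrac12w''q\big),\\
J_2&=\int m\phi^2\big(\lambda w'+\tfrac12(|\varsigma|^2-a)w''\big),\\
J_3&=\frac pr\int\omega^{p-1}\big(wS+w'\,\varsigma\cdot\Xi\big)-(p-1)\int\omega^pw'\,\varsigma\cdot\eta,\\
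J_4&=\frac{p(p-1)}2\int\frac wm\,\omega^{p-2}\Big|\frac\Xi r-\omega\eta\Big|^2 .
\end{aligned}
$$
Lemma 5.1 bounds $J_1$. For the other terms write
$$
\mathcal D=\int wm|\nabla\phi|^2,\qquad\mathcal R=\nu\int wE\,(\omega^{p-2}+\omega^p),
$$
and recall that $|w'|+|w''|\lesssim w$.

*The term $J_2$.* We have $mw'=\operatorname{div}(w\nabla z)-w\Delta z-\frac12w'q$. Integration by parts and Young's inequality, together with $\lambda^2\lesssim\nu\mu$ and (5.4), give
$$
J_2\le\tfrac18\mathcal D+\int w\Big(G+\frac{1-\beta}{20}q^2\Big)\phi^2+C\mathcal R .
$$

*The term $J_3$.* By (5.3) and (5.4),
$$
\frac1r\big(wS+w'\varsigma\cdot\Xi\big)=\frac br\big(w\nabla z\cdot\nabla q-4uwq-\beta w'q\big)+O(\nu wE).
$$
The bracket on the right is linear in $q$ and cannot be absorbed directly. However, by (5.7) it equals
$$
w\nabla z\cdot\nabla q+w'q=\operatorname{div}(wq\nabla z)-w'q^2-wq\Delta z .
$$
The last two terms are $O(wE)$. After integration by parts, the divergence contributes at most $C_p\nu\int w|q|\sqrt m\,\omega^{p-2}|\nabla\omega|$. Hence $J_3\le\frac18\mathcal D+C_p\mathcal R$.

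*The term $J_4$.* By (5.3) and (5.4), $m^{-1}|\Xi/r-\omega\eta|^2\lesssim\nu E(1+\omega^2)$. So $J_4\le C_p\mathcal R$.

Take $p\ge\max\{6,C_d+1\}$. The total coefficient of $\mathcal D$ is then at most $-\frac{4(p-1)}p+3+\frac14\le0$. With $c=(1-\beta)/20$, the expression (5.10) is at most
$$
\int wE\big(-c\,\omega^p+C_p\nu(\omega^{p-2}+\omega^p)\big)\le C_p'\,\nu^{p/2}\int E
$$
for small $\delta$. Here we used that the integrand is non-positive unless $\omega^2\lesssim_p\nu$. The spacetime integral of $E$ is moderate by Lemma 2.2, and $\omega(0)=0$. Localising the martingale and applying Fatou's lemma finishes the proof. ∎

**Lemma 5.3.** *Let $K\ge1$ and $M=K\log(1/\delta)$. Then w.o.p. $|\omega|\le\frac14$ and $|\nabla\xi|\le\delta^{-N}$ on $\{|z|\le2M\}$.*

*Proof.* Fix $L$. On $\{|z|\le2M+1\}$ we have $wm\gtrsim\delta^{8K}$. For $p$ large in terms of $K$ and $L$, Proposition 5.2 and Markov's inequality give
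$$
\iint_{\{|z|\le2M+1\}}\omega^p\le\delta^{\theta p/4} \tag{5.11}
$$
outside an event of probability $O(\delta^L)$.

By Lemma 2.2 and the first paragraph of Appendix A, the $C_t^{1/3}C_x^3$ norms of $z$ and $\int\Xi\cdot dB$ are at most $\delta^{-N}$ w.o.p. So every point of $\{|z|\le2M\}$ is the top of a backward parabolic cylinder, of radius a fixed power of $\delta$, whose part in $\{t\ge0\}$ lies in $\{|z|\le2M+1\}$.

The function $\xi-\int\Xi\cdot dB$ has zero initial value. It solves a heat equation whose lower order coefficients and source are bounded by $\delta^{-N}$. By (5.11), its $L^2$ norm on each cylinder is at most $\delta^{-N}$. Local parabolic estimates then bound $|\nabla\xi|$, and the spacetime $C^{1/3}$ norm of $\omega$, by $\delta^{-N}$ on the cylinder of half the radius.

If $|\omega|>\frac14$ at the top point, then $|\omega|\ge\frac18$ on a subset of the cylinder of measure at least $\delta^N$. Since $N$ does not depend on $p$, this contradicts (5.11) when $p$ is large and $\delta$ is small. ∎

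### 5.3 Proof of Theorem 2.4

Let $\tau$ be the first time that a bound of Lemma 5.3, or the bound $\|z(t)\|_{C^3}\le\delta^{-N}$, fails. W.o.p. this does not happen before the final time. Up to $\tau$, consider
$$
\underline Z=z+h\,\vartheta(z/M)\,\psi,\qquad\underline u=\tanh\underline Z .
$$
We check the hypotheses of Lemma 2.3 for $\underline u$ and $u_{s+h}$.

*The region $|z|\le M$.* The martingale part of $\underline Z$ is exactly that of (5.2). By Taylor's formula, the drift in (5.2) evaluated at $\underline Z$ is
$$
\Delta z-2uq+\lambda+h\big(\mathcal L\psi-2gq\psi+4bu+b\lambda+\ell\big)+O(h^2\delta^{-N}).
$$
Choose $N_0$ so large that the remainder is at most $h\ell/4$, and that $hr\le1$ and $h|\psi|\le1$ on $\{|z|\le2M\}$. By (5.9), the actual drift of $\underline Z$ is smaller than the displayed one by at least $h\ell/4$. Thus $e_1\le-\frac14h\ell\,g(\underline u)$ and $e_2=0$.

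*The region $|z|\ge M$.* Here $\underline Z$ satisfies (5.2) up to errors $O(\delta^{-N})$ in the drift and in the noise coefficient. In the equation for $\underline u$, these are multiplied by $g(\underline u)\lesssim\delta^{2K}$. So $|e_1|+|e_2|\lesssim\delta^{2K-N}$.

*The initial time.* We have $\xi=0$ and $m\le1$. On $\{|z|\le2M\}$ this gives
$$
\underline Z\le z+\tfrac54hr\le z+h(bz+2\kappa r)=Z .
$$
Elsewhere $\underline u$ and $u_{s+h}$ are within $O(\delta^{2K})$ of the same value $\pm1$.

Also $|\nabla\underline u|\le\delta^{-N}$ everywhere. Returning to the original variables changes these bounds only by fixed powers of $\delta$. Since $K$ is arbitrary, Lemma 2.3 gives $\underline u\preceq u_{s+h}$.

On $\{|z|\le M\}$, (5.9) yields $\underline u\ge\tanh(z+hr/4)\ge u+\frac18hr\,g(u)$. Elsewhere $\underline u\ge u$ and $g(u)\lesssim\delta^{2K}$. This proves (5.1).

The number of steps, $h^{-1}$, is polynomial in $\delta^{-1}$. Summing (5.1) therefore gives $u_0\preceq u_1$.

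In case (b) we have $r\ge\frac12\delta^{-\theta}$ at every step. W.o.p., at every point where $u_0\ge-\frac12$, all the intermediate values satisfy $u_s\ge-\frac34$, so that $g(u_s)\ge\frac14(1-u_s)$. At such points (5.1) gives
$$
1-u_{s+h}\le\big(1-\tfrac1{64}h\delta^{-\theta}\big)(1-u_s)+\delta^L .
$$
Hence $1-u_1\le2e^{-\delta^{-\theta}/64}+h^{-1}\delta^L$. As $L$ is arbitrary, the second assertion follows. ∎

## Appendix A. Polynomial bounds

If $\Xi$ is progressively measurable and all its $L^\infty_tC_x^k$ norms are moderate, then all $C_t^{1/3}C_x^k$ norms of $\int\Xi\cdot dB$ are moderate. This follows from the Burkholder–Davis–Gundy inequality in Sobolev spaces, Kolmogorov's criterion and Sobolev embedding.

*Proof of Lemma 2.2.* Rescale to $\varepsilon=1$ as in Section 5.1, and let $W=\int\varsigma\cdot dB+\int\lambda\,dt$. Then $y=z-W$ solves
$$
\partial_ty=\Delta y-2uq+\Delta W
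$$
pathwise. This equation has a unique local smooth solution, so it suffices to prove a priori bounds that are polynomial in $\delta^{-1}$ and in the norms of $W$. At a spatial extremum of $y$ we have $q=|\nabla W|^2-1$, which bounds $\|y\|_\infty$.

For the gradient we use Bernstein's method. Let $R\ge2$ bound $\|W\|_{C_t^{1/3}C_x^3}$, and put $t_R=\frac12R^{-3}$. On an interval $[t_1,t_1+2t_R]$, redefine $y=z-(W-W_{t_1})$, so that $\|z-y\|_{C^3}\le1$. With $k=|\nabla y|$, differentiating the equation gives
$$
(\partial_t-\mathcal L)k^2\le-gk^4+C(1+k^2),\qquad(\partial_t-\mathcal L)y=2uk^2+O(1).
$$
Since $|\tanh y-u|+\cosh^{-2}y\le Cg$, we also have
$$
(\partial_t-\mathcal L)\log\cosh y\ge(2-Cg)k^2-C .
$$
Let $s=t-t_1$ and $\Phi=sk^2-(C+1)\log\cosh y$. Then
$$
(\partial_t-\mathcal L)\Phi\le-k^2+gk^2(C'-sk^2)+C',
$$
which is negative where $sk^2>C'$. By the maximum principle $\Phi\le C'$. Thus $t_Rk^2\lesssim1+|y|$ on the second half of the interval. For $t_1=0$, take $s=t+t_R$ and use $|\nabla z^0|\le1$ to cover the whole interval.

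So $\nabla z$ is moderate. Duhamel's formula now gains half a spatial derivative at a time, with polynomial bounds at each step. The time regularity follows from the equation. ∎

## Appendix B. Comparison principle with small errors

*Proof of Lemma 2.3.* Enlarge $N$ so that $|\nabla u|\le\delta^{-N}$ w.o.p. We may assume $L\ge N+3$ and $K>L$. Let $y=\underline u-u$. Let $\tau'$ be the minimum of $\tau$, the first time $\|\nabla u\|_\infty$ exceeds $\delta^{-N}$, and the first time $\max y=\delta^L$.

We have $2-|\varsigma|^2\ge\frac1{2A}$ and $\varepsilon|\lambda|\le\frac1{8A}$. Hence $F'(v)\le0$ for $\frac34\le|v|\le1$, and $|F'|\lesssim\delta^{-2}$ on $[-1,1]$. Where $0\le y\le\delta^L$, it follows that
$$
F(\underline u)-F(u)\le C\delta^{L-2}\mathbf 1_{|\underline u|\le7/8}\le\delta^Ng(\underline u),
$$
and so $F(\underline u)-F(u)+e_1\le\delta^K$.

Let $j$ be a convex $C^2$ function with $j=0$ on $(-\infty,0]$, $j'=1$ on $[\delta^K,\infty)$, and $j''\le2\delta^{-K}$. Apply Itô's formula to $\int j(y)$. The Laplacian contributes a non-positive term. Since $j''$ is supported in $[0,\delta^K]$, the Itô correction is at most
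$$
Cj''(y)(\varepsilon^{-2}y^2+|e_2|^2)\lesssim\delta^{K-2}.
$$
Therefore $\mathbb E\big[\mathbf 1_{\mathcal E}\int j(y(\tau'))\big]\lesssim\delta^{K-2}$.

If $\max y(\tau')=\delta^L$ and the gradient bounds hold, then $y(\tau')\ge\frac12\delta^L$ on a ball of radius $\frac14\delta^{L+N}$. In that case $\int j(y(\tau'))\gtrsim\delta^{L+d(L+N)}$. Markov's inequality gives the claim with $K=2+2L+d(L+N)$. ∎
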